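\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\mfa}{\mathfrak A}
\newcommand{\mS}{\mathcal S}
\newcommand{\mE}{\mathcal E}
\newcommand{\mC}{\mathcal C}
\newcommand{\E}{\mathsf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\renewcommand{\i}{\mathrm i}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dist}{\mathrm{dist}}

\title{Energy transfer, Lieb-Robinson bounds and the existence of thermalizing quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct translation invariant quantum spin systems, in every dimension and for every spin, whose only translation invariant stationary states are mixtures of equilibrium states. In these systems every exponentially clustering, translation invariant state approaches, for most times, the equilibrium states of its own energy density. Moreover, the energy is the only extensive conserved quantity with a quasilocal density. The dynamics is Hamiltonian, and the interaction decays faster than any exponential. It can be chosen arbitrarily close to any classical interaction, for instance that of the Ising model. The proof combines local creation operators of prescribed energy transfer with the Anosov-Katok method of approximation by conjugation.
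\end{abstract}

\section{Introduction}

Thermodynamics presupposes that a large isolated system approaches equilibrium when it is left alone. Deriving this `zeroth law' from reversible dynamics is an old problem, see \cite[Appendix I.1]{Si93} and \cite{JPT}. For infinite systems it has two standard forms. The first is the \emph{ergodic hypothesis} of hydrodynamics: every translation invariant stationary state is a mixture of equilibrium states. The second is \emph{thermalization}: simple initial states evolve towards equilibrium at the temperature fixed by their energy. Both are believed to hold for typical interactions. However, we know of no short range Hamiltonian with a non-trivial dynamics for which either has been proven. In this paper we show that such Hamiltonians exist.

To describe the result, let $\mfa$ be the quasilocal algebra of a spin system on $\Z^d$, with translations $\theta_x$. A Hamiltonian $\sum_x\theta_x(h)$ is specified by its energy density $h\in\mfa$, and we write $\tau^h$ for its dynamics. Arbitrarily close to any classical density we find a density $h$, with tails decaying faster than any exponential, such that:
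\begin{enumerate}
\item Every translation invariant and $\tau^h$-invariant state is a mixture of equilibrium states of $h$ (Theorem~\ref{main}(a)). No regularity or entropy assumption is made on the state.
\item If $\omega$ is translation invariant and exponentially clustering, then $\omega\circ\tau^h_t$ approaches the set of equilibrium states of energy $\omega(h)$, outside of a set of times of density zero (Theorem~\ref{main}(b)). This covers all translation invariant product states, at all energies.
\item Under a non-triviality condition, every conserved density $Q\in\mfa$ is equivalent to $c_1h+c_2$, however slowly its tails decay (Corollary~\ref{charges}).
\end{enumerate}
This is an existence theorem. The interactions we obtain are not of finite range, and we prove nothing about a preassigned model such as the Heisenberg model.

Our use of energy transfer resembles an idea which Bachmann, Dybalski and Naaijkens \cite{BDN} developed for scattering theory on the lattice. Smearing an observable in time prescribes its energy transfer (or Arveson spectrum), and the Lieb-Robinson bound keeps the result well localized. In \cite{BDN} this yields operators which create particles from a ground state. We use creation operators of a different kind. An operator $W$ of \emph{zero} energy transfer replaces the atypical contents of a large cube by a droplet of equilibrium. The droplet carries two small tags, which are superpositions of many codes. Changing the code has non-zero energy transfer under a second, classical Hamiltonian $K$. Therefore tags are almost absent from $K$-invariant states, and in such states droplets are created but almost never annihilated. This is the source of irreversibility.

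Suppose now that $D$ is a classical density with periodic dynamics. The translates of $W+W^*$ generate automorphisms $\gamma_s$ which commute with $\tau^D$. The Hamiltonian $D+\epsilon\gamma_s^{-1}(K)$ is as close to $D$ as we wish. For rational $\epsilon$ it is again conjugate to a classical Hamiltonian with periodic dynamics. Yet its stationary states are closer to equilibrium than those of $D$, by a factor $1-s^2$ and up to an error $O(s^3)$, no matter how small $\epsilon$ is. We iterate this step with $s_k\to0$ and $\sum_k s_k^2=\infty$. Translation invariance is never broken, since each droplet is created in a superposition of all positions.

Let us compare this with the literature. For classical particles and oscillators the ergodic hypothesis has been established after adding noise to the dynamics \cite{OVY,FFL}, or within a restricted class of stationary states \cite{GS}. For quantum fermions it is an assumption in the derivation of the Euler equations \cite{NY}. The KMS condition follows from dynamical stability and asymptotic abelianness in time \cite{HKT}, which are themselves hypotheses on the dynamics. The framework closest to ours is that of Jak\v si\'c, Pillet and Tauber \cite{JPT}. They formulate the problem of approach to equilibrium for lattice systems and derive structural consequences of its occurrence.

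Thermalization has been proven under assumptions on the conserved charges \cite{Do}, or on the spectrum and the energy distribution of the initial state \cite{MAMW}. It is also known for typical initial states at high temperature \cite{PC}, and for the coarse-grained density of certain free fermion chains \cite{ST1}. Eigenstate thermalization holds for typical translation invariant Hamiltonians without a locality constraint \cite{SHRE}. The absence of \emph{strictly local} conserved quantities has been shown in many concrete models \cite{Sh,ST2}, by methods which do not reach densities with tails.

Several ingredients of our proof come from elsewhere. The iteration is the approximation by conjugation of Anosov and Katok \cite{AK,FK}. That a very weak perturbation may enforce equilibrium goes back to Deutsch \cite{De}. Compression of an atypical subspace at fixed energy is familiar from quantum information theory \cite{Sc,BHORS}. Our frames are markers in the sense of symbolic dynamics \cite{He,AGM}. The normalization of the generator of $\gamma_s$ is that of a collective excitation under blockade \cite{Lu}.

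Section~\ref{framework} fixes the setting. Section~\ref{transfer} introduces solvable Hamiltonians, frames and tags. The construction and the main theorem are in Section~\ref{approach}. Section~\ref{consequences} treats conserved quantities and eigenvectors, Section~\ref{examples} gives examples, and Section~\ref{outlook} lists open questions. A counting argument and two facts about clustering states are proven in the appendices.

\section{Framework and preliminaries}\label{framework}

\subsection{Quasilocal algebra and energy densities}

Let $d\geq1$ and equip $\Z^d$ with the maximum norm $|\cdot|$. Each site carries the space $\mathbb C^q$, $q\geq2$, with basis $|0\rangle,\ldots,|q-1\rangle$. A \emph{configuration} is an assignment of the symbols $0,\ldots,q-1$ to a set of sites. We denote by $\mfa_{\rm loc}$ the local observables, by $\mfa$ their norm closure, and by $\tr$ the tracial state.

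For $A\in\mfa$ and $r\in\mathbb N_0$, let $A^{(r)}$ be the normalized partial trace of $A$ over the complement of $[-r,r]^d$. We set
\[
\|A\|_\lambda:=\|A\|+\sup_{r}\e^{\lambda r}\|A-A^{(r)}\|,\qquad
\mfa_{\exp}:=\{A\in\mfa\,|\,\|A\|_\lambda<\infty\text{ for all }\lambda>0\}.
\]
This is a Fr\'echet space, contained in the algebra of almost local observables of \cite{BDN}.

\begin{definition}
A \emph{density} is a self-adjoint $h\in\mfa_{\exp}$. It is \emph{classical} if it is local and diagonal in the basis of configurations. A classical density is \emph{rational} if its diagonal entries are rational.
\end{definition}

A density defines the translation invariant interaction $\Phi([-r,r]^d+x):=\theta_x(h^{(r)}-h^{(r-1)})$, with $h^{(-1)}:=0$. Its terms decay faster than any exponential of their diameter.

\subsection{Lieb-Robinson bounds and dynamics}

For a density $h$ and $A\in\mfa_{\exp}$ put $\delta_h(A):=\i\sum_x[\theta_x(h),A]$. The following is standard \cite{LR,NOS,NSY}.

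\begin{theorem}\label{LRB}
The closure of $\delta_h$ generates a strongly continuous group $\tau^h$ of automorphisms commuting with translations, and $\mfa_{\rm loc}$ is a core. For every $\lambda>0$ there are $c_\lambda,v_\lambda$ such that
\[
\|[\tau^h_t(A),B]\|\leq c_\lambda\|A\|\|B\|\,|X|\,\e^{\lambda(v_\lambda|t|-\dist(X,Y))}
\]
for $A,B$ supported in disjoint finite sets $X,Y$.
\end{theorem}

Let $\mS$ be the set of translation invariant states. It is convex, and compact and metrizable in the weak$^*$ topology.

\begin{lemma}\label{dyn}
Let $g,h,h_k$ be densities.
\begin{enumerate}
\item[(a)] $\tau^g_s$ maps $\mfa_{\exp}$ onto itself, and $\tau^g_s\tau^h_t\tau^g_{-s}=\tau_t^{h'}$ with $h'=\tau^g_s(h)$.
\item[(b)] $\nu(\delta_g(h))=-\nu(\delta_h(g))$ for $\nu\in\mS$. In particular $\nu(\tau^h_t(h))=\nu(h)$.
\item[(c)] If $h_k\to h$ in $\mfa_{\exp}$, then $\tau_t^{h_k}(A)\to\tau^h_t(A)$ for all $t$ and $A\in\mfa$.
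\end{enumerate}
\end{lemma}
\begin{proof}
We argue as in \cite[Appendix C]{BDN}. The partial trace is an average over conjugations by unitaries supported outside $[-r,r]^d$. Hence Theorem~\ref{LRB} shows that $X=\tau^g_s(A^{(\lfloor r/2\rfloor)})$ satisfies $\|X-X^{(r)}\|=O(\e^{-\lambda r})$ for every $\lambda$. This gives the first claim of (a). The two groups in the second claim have generators which agree on the core $\mfa_{\exp}$. Part (b) follows by substituting $x\to-x$ in the sum defining $\delta_g$. Part (c) is the Trotter-Kato theorem, since $\delta_{h_k}(A)\to\delta_h(A)$ for local $A$.
\end{proof}

\subsection{Equilibrium states and clustering}

Let $S(\nu)$ be the mean entropy of $\nu\in\mS$. We use the following facts, see \cite[Section 6.2.4]{BR}. It is the infimum over cubes of the entropy per site. It is affine and upper semicontinuous, so that $S(\int\nu\,d\mu)=\int S(\nu)\,d\mu$. Its maximum is attained only at $\tr$. Finally, $S(\nu\circ\tau^g_s)=S(\nu)$ for local $g$ \cite{LaR}.

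\begin{definition}
A state $\nu\in\mS$ is an \emph{equilibrium state} of $h$ if it maximizes $aS(\nu)-b\,\nu(h)$ over $\mS$ for some $(a,b)\neq(0,0)$ with $a\geq0$. We denote the set of these states by $\mE_h$, and put $\mE_h(e):=\{\nu\in\mE_h\,|\,\nu(h)=e\}$.
\end{definition}

This is the Gibbs variational principle at inverse temperature $\beta=b/a\in[-\infty,\infty]$. For finite $\beta$ it is equivalent to the KMS condition \cite{BR,AM}, but our construction does not use this. Let $[e_-(h),e_+(h)]$ be the range of $\nu(h)$ on $\mS$.

\begin{lemma}\label{eq}
\begin{enumerate}
\item[(a)] If $e_-(h)<e<e_+(h)$, then $\mE_h(e)$ consists of the states of maximal entropy among those of energy $e$. If $e=e_\pm(h)$, it consists of all states of energy $e$. In both cases it is non-empty, compact and convex.
\item[(b)] If $\|h_k-h\|\to0$, $\nu_k\in\mE_{h_k}$ and $\nu_k\to\nu$, then $\nu\in\mE_h$.
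\end{enumerate}
\end{lemma}
\begin{proof}
The maximal entropy is a concave function of $e$, so it has a finite slope of support at each interior point. A maximizer with $a=0$ has energy $e_\pm(h)$, and conversely. This gives (a). For (b), normalize $a_k^2+b_k^2=1$, pass to a convergent subsequence and use upper semicontinuity of $S$.
\end{proof}

For self-adjoint $O$ and $\eta\geq0$ we measure equilibrium values by
\[
b_h(O):=\max_{\nu\in\mE_h}\nu(O),\qquad b^\eta_h(O,e):=\max\{\nu(O)\,|\,\nu\in\mE_h,\ |\nu(h)-e|\leq\eta\}.
\]

\begin{definition}
For $\kappa\geq1$, let $\mC_\kappa$ be the set of $\omega\in\mS$ with
\[
|\omega(AB)-\omega(A)\omega(B)|\leq\kappa\|A\|\|B\|\,|X||Y|\,\e^{-\dist(X,Y)/\kappa}
\]
for $A,B$ supported in disjoint finite sets $X,Y$. A state is \emph{clustering} if it lies in some $\mC_\kappa$.
\end{definition}

\section{Energy transfer, frames and tags}\label{transfer}

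\subsection{Solvable densities}

An observable $A$ has \emph{energy transfer} $E$ under $h$ if $\tau^h_t(A)=\e^{\i Et}A$. For $A\neq0$ this means that its Arveson spectrum is a single point. If $E\neq0$, then $A$ has zero expectation in every $\tau^h$-invariant state.

If $D$ is a rational classical density, each local observable is a finite sum of local observables with energy transfers in one fixed discrete subgroup of $\mathbb R$. Hence $\tau^D$ is periodic. For a periodic group $\tau^h$ we write $\E_h$ for the average of $\tau^h_t$ over a period. It is a contraction, and it projects onto energy transfer zero. The map $\E_D$ preserves $\mfa_{\rm loc}$.

\begin{definition}
We write $h\simeq h'$ if $\delta_h=\delta_{h'}$ and $\nu(h)=\nu(h')$ for all $\nu\in\mS$. A density $h$ is \emph{solvable} if $h\simeq\alpha(D)$, where $D$ is rational classical and $\alpha$ is a finite product of automorphisms $\tau^g_s$ with local $g$.
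\end{definition}

In that case $\tau^h=\alpha\tau^D\alpha^{-1}$ is periodic. Moreover, $\nu\mapsto\nu\circ\alpha$ maps $\mE_h(e)$ onto $\mE_D(e)$.

\begin{lemma}\label{twoscale}
Let $\tau^h$ and $\tau^v$ be commuting periodic groups, and let $P$ be a period of $\tau^h$. For $\epsilon,T>0$ and $\|O\|\leq1$,
\[
\Big\|\frac1T\int_0^T(\tau^h_t-\E_h)\,\tau^v_{\epsilon t}(O)\,dt\Big\|\leq\frac{2P}T+2\sup_{|u|\leq\epsilon P}\|\tau^v_u(O)-O\|.
\]
\end{lemma}
\begin{proof}
On each full period, replace $\tau^v_{\epsilon t}(O)$ by its value at the left endpoint. The resulting integral vanishes. The incomplete period contributes at most $2P/T$.
\end{proof}

\subsection{Frames}

Let $r\geq3$, $L:=r^3+1$ and $G:=\{r+1,2r+1,\ldots,L-r\}$. The \emph{frame of order $r$} is the following partial configuration on the cube $[1,L]^d$:
\begin{itemize}
\item it has the symbol $1$ on the \emph{border}, that is, on the sites with some coordinate in $[1,r]\cup[L-r+1,L]$;
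\item it has the symbol $0$ on the grid $G^d$.
\end{itemize}
The fraction of prescribed sites tends to zero as $r\to\infty$. A \emph{cell} is a cube of side $r-1$ whose coordinates lie strictly between consecutive elements of $G$. Cells contain no prescribed sites. Two partial configurations \emph{conflict} at a site if they prescribe different symbols there.

\begin{lemma}\label{frames}
Let $0\neq u\in\Z^d$.
\begin{enumerate}
\item[(a)] If $|u|<L-r$, the frame conflicts with its translate by $u$ at two sites whose distance is at least $L-2r-|u|$.
\item[(b)] If $|u|\geq L-r$, the translated cube meets $[1,L]^d$ only in its border.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (b) is clear. In (a) we may assume $u_1>0$, by the reflection and permutation symmetries of the frame. The interval $[1+u_1,r+u_1]$ lies in $[2,L-1]$, so it contains an element $z_1\in G$. For $j\geq2$ the interval $[1+u_j,L+u_j]$ contains $r+1$ or $L-r$; call this element $z_j$. The site $z$ lies in the grid and in the translated border, so it is a conflict. Exchanging the roles of the two frames gives a conflict $z'$ with $z'_1\in[L-r+1,L]$.
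\end{proof}

\subsection{Tags}\label{tags}

Let $D$ be a rational classical density supported in $[-R,R]^d$, and let $m$ be large. Denote by $M$ the projection onto the frame of order $m$, and fix one of its cells.

Consider the configurations on this cell which equal $0$ within distance $2R$ of its complement. There are $q^{(m-1-4R)^d}$ of them, and their energies inside the cell take $O(m^d)$ values. Hence we can choose $N\geq2^{m/2}$ of them, $c_1,\ldots,c_N$, with equal energy. Replacing one of these \emph{codes} by another does not change the energy, whatever the surrounding configuration. We define
\[
K:=\sum_{j=1}^Nj\,M\otimes|c_j\rangle\langle c_j|,\qquad
\Pi:=M\otimes|\chi\rangle\langle\chi|,\qquad
\chi:=N^{-1/2}\sum_{j=1}^N|c_j\rangle .
\]
Thus $K$ is a rational classical density. We call a translate of the projection $\Pi$ a \emph{tag}.

\begin{lemma}\label{taglemma}
\begin{enumerate}
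\item[(a)] $\Pi$ has energy transfer zero under $D$. Every $\tau^K$-invariant state $\rho$ satisfies $\rho(\Pi)\leq2^{-m/2}$.
\item[(b)] For fixed local $O$ we have $\nu(\tau^K_u(O))-\nu(O)\to0$ as $m\to\infty$, uniformly in $\nu\in\mS$ and $u\in\mathbb R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The operator $T_{jk}:=M\otimes|c_j\rangle\langle c_k|$ has energy transfer zero under $D$, by the choice of the codes. Let $x\neq0$. By Lemma~\ref{frames}, either $\theta_x(K)$ annihilates $T_{jk}$ from both sides, or it is diagonal and does not involve the chosen cell. In both cases it commutes with $T_{jk}$. Hence $T_{jk}$ has energy transfer $j-k$ under $K$, and $\rho(\Pi)=N^{-1}\sum_j\rho(T_{jj})\leq N^{-1}$.

(b) Let $L=m^3+1$. The support of $K$ has $o(L^d)$ sites. So the set $X$ of those $x$ for which the supports of $\theta_x(K)$ and $O$ meet has $o(L^d)$ elements. With $K_X:=\sum_{x\in X}\theta_x(K)$ we have $\tau^K_u(O)=\e^{\i uK_X}O\e^{-\i uK_X}$. The projection onto the range of $K_X$ is dominated by $\sum_{x\in X}\theta_x(M)$. The Cauchy-Schwarz inequality therefore gives
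\[
|\nu(\tau^K_u(O))-\nu(O)|\leq4\|O\|\,(|X|\,\nu(M))^{1/2}.
\]
By Lemma~\ref{frames}(a), the translates of $M$ by the points of a cube of side $L-m$ are mutually orthogonal. Hence $\nu(M)\leq(L-m)^{-d}$.
\end{proof}

\section{Approach to equilibrium}\label{approach}

In Subsections~\ref{creation} and~\ref{relaxation} we make the following {\bf standing assumptions}:
\begin{enumerate}
\item $D$ is a rational classical density supported in $[-R,R]^d$.
\item $O_1,\ldots,O_p$ are local and self-adjoint, of norm at most one, and of energy transfer zero under $D$.
\item $\eta\in(0,1]$ is fixed and $m$ is large.
\end{enumerate}
The symbol $o(1)$ refers to $m\to\infty$ and is uniform in the states involved. Throughout this section, $C$ denotes constants depending \emph{only on $d$}.

\subsection{Creation operators of droplets}\label{creation}

Put $r:=m^3+2$, $\ell:=r^3+1$, $B:=[1,\ell]^d$ and $n:=\ell^d$. Note that $n$ is polynomial in $m$. The \emph{collar} of $B$ consists of the sites outside $B$ within distance $2R$ of it. Let $H_B$ be the sum of those $\theta_x(D)$ with $([-R,R]^d+x)\cap B\neq\emptyset$.

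A \emph{sector} is the span of the configurations on $B$ and its collar with a given collar configuration and a given value of $H_B$. An operator on these sites which preserves all sectors has energy transfer zero under $D$.

Let $\bar O_i$ be $n^{-1}$ times the sum of the translates of $O_i$ supported in $B$. It preserves all sectors, and $\|[\bar O_i,\bar O_j]\|=O(1/n)$. For large $m$ the spectrum of $H_B/n$ lies within distance $\eta$ of $[e_-(D),e_+(D)]$, as one sees by repeating a configuration periodically. We may thus define
\[
t_i:=b^\eta_D(O_i,H_B/n),\qquad P_i:=\mathbf 1(\bar O_i-t_i>\eta).
\]
The operator $t_i$ is a scalar in each sector, and $\|t_i\|\leq1$. The range of $P_i$ consists of vectors in which $O_i$ exceeds all its equilibrium values at that energy. The next lemma, proven in Appendix~\ref{counting}, says that there are few such vectors.

\begin{lemma}\label{count}
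For each $m$ let a partial configuration be prescribed on a set $F\subset B$, with $|F|=o(n)$. Then for large $m$, in every sector, the number of configurations which extend it is at least $2\sum_i\operatorname{rank}P_i$, where the ranks are taken in that sector.
\end{lemma}

Place the frame of order $r$ on $B$. Choose two of its cells, contained in the set of sites within distance $\ell/8$ of the centre of $B$, at mutual distance at least $r$. A cell has side $m^3+1$, so each accommodates a tag. Let $\mathcal M$ be the subspace on which the frame of order $r$ and both tags are present.

We apply Lemma~\ref{count} to the partial configuration formed by the three frames and two copies of the code $c_1$. Replacing $c_1$ by $\chi$ is an isometry which preserves sectors. Hence, in every sector,
\begin{equation}\label{room}
\dim\Big(\mathcal M\cap\bigcap_i\ker P_i\Big)\geq\dim\mathcal M-\sum_i\operatorname{rank}P_i\geq\sum_i\operatorname{rank}P_i .
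\end{equation}
Now set
\[
Y:=\sum_i(\bar O_i-t_i-\eta)_+,\qquad A:=\min(1,Y/\eta).
\]
These operators preserve sectors, and the range of $A$ is the sum of the ranges of the $P_i$. By (\ref{room}) there is a sector preserving partial isometry $V$ which maps the range of $A$ isometrically into $\mathcal M\cap\bigcap_i\ker P_i$.

\begin{definition}
The \emph{creation operator} of a droplet is $W:=VA^{1/2}$. We write $W_x:=\theta_x(W)$.
\end{definition}

Thus $W$ has energy transfer zero under $D$, and $W^*W=A\leq1$.

\begin{lemma}\label{lindblad}
For each $i$,
\[
W^*\bar O_iW-\tfrac12(A\bar O_i+\bar O_iA)\leq t_i+2\eta-\bar O_i+o(1).
\]
\end{lemma}
\begin{proof}
Put $Z:=(1-A)^{1/2}$. The left-hand side equals
\[
W^*\bar O_iW+Z\bar O_iZ+\tfrac12[Z,[Z,\bar O_i]]-\bar O_i .
\]
The operator $Z$ arises from the $\bar O_j-t_j$ by sums and by fixed continuous functions on bounded intervals. Polynomial approximation therefore gives $\|[Z,\bar O_i]\|=o(1)$. The range of $W$ lies in $\ker P_i$, so $W^*\bar O_iW\leq(t_i+\eta)A$. Finally, $\bar O_i\leq t_i+\eta+Y$, and $Z$ vanishes where $Y\geq\eta$. Hence $Z\bar O_iZ\leq(t_i+2\eta)(1-A)$.
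\end{proof}

\subsection{Relaxation at second order}\label{relaxation}

We define a local density and its dynamics by
\[
g:=n^{-1/2}(W+W^*),\qquad\gamma_s:=\tau^g_s .
\]
Since $\delta_D(g)=0$, Lemma~\ref{dyn}(a),(b) shows that
\begin{equation}\label{commute}
\gamma_s\tau^D_t=\tau^D_t\gamma_s,\qquad\gamma_s(D)\simeq D .
\end{equation}

\begin{lemma}\label{blockade}
If $X$ is supported in a cube of side $2\ell$, then $\|\delta_g^k(X)\|\leq C\|X\|$ for $k=1,2,3$. In particular $\|\gamma_s(X)-X\|\leq C|s|\|X\|$.
\end{lemma}
\begin{proof}
Partition $\Z^d$ into cubes $\Lambda$ of side $\lfloor\ell/2\rfloor$. For distinct $x,y\in\Lambda$ the ranges of $W_x$ and $W_y$ are orthogonal, by Lemma~\ref{frames}(a). Hence
\[
\Big\|\sum_{x\in\Lambda}W_x\Big\|^2=\Big\|\sum_{x\in\Lambda}W_x^*W_x\Big\|\leq n .
\]
So each operator $\sum_{x\in\Lambda}\theta_x(g)$ has norm at most $2$, and it is supported in a cube of side $2\ell$. At most $C$ of these operators enter a commutator of depth three with $X$.
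\end{proof}

The next proposition is the central estimate. In a state with few tags, the reversible evolution $\gamma_s$ acts to second order as a relaxation towards equilibrium.

\begin{proposition}\label{relax}
Let $\rho\in\mS$ satisfy $\rho(\Pi)\leq n^{-3}$. Then for $|s|\leq1$ and each $i$,
\[
\rho(\gamma_s(O_i))\leq(1-s^2)\rho(O_i)+s^2\big(\rho(t_i)+2\eta\big)+C|s|^3+o(1).
\]
\end{proposition}
\begin{proof}
Write $O=O_i$ and $\Gamma:=\sum_{|x|\leq3\ell}\theta_x(g)$. Taylor's formula and Lemma~\ref{blockade} give
\begin{equation}\label{taylor}
\gamma_s(O)=O+\i s[\Gamma,O]+s^2\Big(\Gamma O\Gamma-\tfrac12\Gamma^2O-\tfrac12O\Gamma^2\Big)+\mathcal R,\qquad\|\mathcal R\|\leq C|s|^3 .
\end{equation}
We work in the GNS representation of $\rho$, with cyclic vector $\Omega$. Each of the two tags $\Pi'$ of the droplet at $y$ satisfies $W_y^*=W_y^*\Pi'$ and $\|\Pi'\Omega\|\leq n^{-3/2}$. Consequently
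\begin{equation}\label{small}
\|W_y^*X\Omega\|\leq n^{-3/2}\|X\|\quad\text{if the support of $X$ misses one of the two tags at $y$.}
\end{equation}
For large $m$ this applies to $X=1$ and $X=O$, for every $y$.

The first order term in (\ref{taylor}) is a sum of $O(n)$ monomials with coefficient $n^{-1/2}$. Each has expectation at most $n^{-3/2}$ in modulus, by (\ref{small}). Their total is $o(1)$.

The second order term is a sum of $O(n^2)$ monomials with coefficients $O(1/n)$. We may therefore discard every monomial whose expectation is at most $n^{-3/2}$ in modulus. By (\ref{small}) this includes those which end with $W_x^*$ or $W_x^*O$, and those which begin with $W_y$ or $OW_y$. There remain
\[
W_y^*OW_x,\qquad OW_y^*W_x,\qquad W_y^*W_xO .
\]
We distinguish three cases.

If $0<|x-y|\leq3\ell/4$, the frames at $x$ and $y$ conflict at two sites of distance at least $\ell/4-2r$. One of these sites lies outside the support of $O$. So all three monomials vanish.

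If $|x-y|>3\ell/4$, both tags at $y$ lie outside the support of $W_x$. One of them also misses the support of $O$. So all three monomials can be discarded by (\ref{small}).

The terms with $x=y$ contribute
\[
\frac1n\sum_x\rho\Big(W_x^*OW_x-\tfrac12W_x^*W_xO-\tfrac12OW_x^*W_x\Big).
\]
A summand vanishes unless the supports of $W_x$ and $O$ meet. We translate it by $-x$. Only $o(n)$ translates of $O$ meet the support of $W$ without being supported in $B$. The sum is therefore
\[
\rho\Big(W^*\bar O_iW-\tfrac12(A\bar O_i+\bar O_iA)\Big)+o(1).
\]
The claim follows from Lemma~\ref{lindblad} and $\rho(\bar O_i)=\rho(O_i)+o(1)$.
\end{proof}

\subsection{The inductive step}

For solvable $h$ and self-adjoint $O$, let
\[
a_h(O):=\max_{\nu\in\mS}\nu(\E_hO).
\]
This is the largest value of $O$ in a translation invariant stationary state.

\begin{proposition}\label{step}
Let $h$ be solvable, $0<s\leq1/2$ and $\kappa\geq1$. Let $\mathcal O\subset\mfa$ be a finite set of self-adjoint observables of norm at most one. Then there is a density $v$ with periodic dynamics commuting with $\tau^h$, such that for every rational $\epsilon$ the density $h+\epsilon v$ is solvable and $\tau_t^{h+\epsilon v}=\tau^h_t\tau^v_{\epsilon t}$. Moreover, for $O\in\mathcal O$:
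\begin{enumerate}
\item[(a)] $|\omega(\tau^v_u(O))-\omega(O)|\leq Cs$ for all $\omega\in\mS$ and $u\in\mathbb R$.
\item[(b)] $\omega(\E_h\E_vO)\leq(1-s^2)\,a_h(O)+s^2\,b_h(O)+Cs^3$ for all $\omega\in\mS$.
\item[(c)] With $w:=1-(1-s^2)^2$, every $\omega\in\mC_\kappa$ satisfies
\[
\omega(\E_h\E_vO)\leq(1-w)\,\omega(\E_hO)+w\,b^s_h(O,\omega(h))+Cs^3 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Write $h\simeq\alpha(D)$ and put $\eta:=s^3$. For $O\in\mathcal O$ choose a local self-adjoint $O'$ with $\|O'\|\leq1$ and $\|O'-\alpha^{-1}(O)\|\leq\eta$. Set $\tilde O:=\E_DO'$. We apply the preceding subsections to the list of all $\tilde O$, and denote by $t$ the operator $t_i$ belonging to $\tilde O$. We choose $m$ so large that $2^{-m/2}\leq n^{-3}$ and that all terms $o(1)$ below are at most $\eta$. Define
\[
\gamma:=\gamma_s,\qquad v:=\alpha\gamma^{-1}(K).
\]
By (\ref{commute}) we have $h+\epsilon v\simeq\alpha\gamma^{-1}(D+\epsilon K)$. Since $D$ and $K$ are both rational classical, the assertions preceding (a) follow.

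(a) We have $\tau^v_u=\alpha\gamma^{-1}\tau^K_u\gamma\alpha^{-1}$. Put $\nu:=\omega\circ\alpha\gamma^{-1}$. By Lemma~\ref{blockade}, $\|\gamma\alpha^{-1}(O)-O'\|\leq Cs$. Hence $\omega(\tau^v_u(O))$ and $\omega(O)$ are within $Cs$ of $\nu(\tau^K_u(O'))$ and $\nu(O')$, respectively. Now apply Lemma~\ref{taglemma}(b).

(b) We first compare equilibrium values. The sets $\mE_D(e)$ are compact, convex and $\tau^D$-invariant. So $\nu\in\mE_D(e)$ implies $\nu\circ\E_D\alpha^{-1}\in\mE_h(e)$. As $2\eta\leq s$, this gives
\begin{equation}\label{bcompare}
b_D(\tilde O)\leq b_h(O)+\eta,\qquad b_D^{2\eta}(\tilde O,e)\leq b^s_h(O,e)+\eta\quad\text{for } e\in[e_-(h),e_+(h)].
\end{equation}
Introduce the states
\[
\rho_0:=\omega\circ\alpha\E_D,\qquad\rho_1:=\rho_0\circ\gamma^{-1},\qquad\rho_2:=\rho_1\circ\E_K .
\]
All three are translation invariant and $\tau^D$-invariant. Since $\E_D$ commutes with $\gamma$,
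\[
\omega(\E_h\E_vO)=\rho_2(\gamma\alpha^{-1}(O))\leq\rho_2(\gamma(\tilde O))+\eta .
\]
The state $\rho_2$ is $\tau^K$-invariant, so $\rho_2(\Pi)\leq n^{-3}$ by Lemma~\ref{taglemma}(a). Proposition~\ref{relax} yields
\begin{equation}\label{outer}
\omega(\E_h\E_vO)\leq(1-s^2)\rho_2(\tilde O)+s^2\rho_2(t)+Cs^3 .
\end{equation}
Here $\rho_2(\tilde O)\leq(\rho_2\circ\alpha^{-1})(\E_hO)+\eta\leq a_h(O)+\eta$, and $t\leq b_D(\tilde O)$. Together with (\ref{bcompare}) this proves (b).

(c) Let $\omega\in\mC_\kappa$ and $e:=\omega(h)$. Both $\Pi$ and $H_B$ have energy transfer zero under $D$, so $\rho_0$ agrees with $\omega\circ\alpha$ on $\Pi$ and on functions of $H_B$. We use Lemma~\ref{cluster}, which is uniform on $\mC_\kappa$. Since $\Pi\leq M$, its part (a) gives $\rho_0(\Pi)\leq n^{-3}$ for large $m$. Its part (b) shows that $|H_B/n-e|\leq\eta$ with probability $1-o(1)$. Hence
\begin{equation}\label{conc}
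\rho_0(t)\leq b_D^{2\eta}(\tilde O,e)+o(1).
\end{equation}
Lemma~\ref{taglemma}(b), and Proposition~\ref{relax} for $\rho_0$ at time $-s$, give
\[
\rho_2(\tilde O)=\rho_1(\tilde O)+o(1)\leq(1-s^2)\rho_0(\tilde O)+s^2\rho_0(t)+Cs^3 .
\]
As $t$ is diagonal, $\E_Kt=t$. Lemma~\ref{blockade} then gives $\rho_2(t)=\rho_1(t)\leq\rho_0(t)+Cs$. Inserting both estimates in (\ref{outer}), we obtain
\[
\omega(\E_h\E_vO)\leq(1-w)\rho_0(\tilde O)+w\,\rho_0(t)+Cs^3 .
\]
It remains to use $\rho_0(\tilde O)\leq\omega(\E_hO)+\eta$, (\ref{conc}) and (\ref{bcompare}).
\end{proof}

\subsection{Thermalizing Hamiltonians}

We can now prove the main result.

\begin{theorem}\label{main}
Let $d\geq1$ and $q\geq2$, let $D$ be a classical density, and let $\lambda,\delta>0$. There is a density $h\in\mfa_{\exp}$ with $\|h-D\|_\lambda<\delta$ which has the following properties.
\begin{enumerate}
\item[(a)] Every $\tau^h$-invariant $\omega\in\mS$ is of the form $\int\nu\,d\mu(\nu)$, where $\mu$ is a probability measure on $\mE_h$.
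\item[(b)] Let $\omega\in\mS$ be clustering and $e:=\omega(h)$. Then all weak$^*$ limit points of
\[
\frac1T\int_0^T\omega\circ\tau^h_t\,dt,\qquad T\to\infty,
\]
lie in $\mE_h(e)$. Moreover, for every open neighbourhood $\mathcal U$ of $\mE_h(e)$,
\[
\lim_{T\to\infty}\frac1T\,\big|\{t\in[0,T]\,|\,\omega\circ\tau^h_t\notin\mathcal U\}\big|=0 .
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $O_1,O_2,\ldots$ be dense in the self-adjoint part of the unit ball of $\mfa$. Put $s_k:=(k+3)^{-1/2}$. Choose a rational classical $h_1$ with $\|h_1-D\|_\lambda<\delta/2$.

Suppose that a solvable $h_k$ has been constructed. Let $P_k$ be a period of its dynamics, and choose $T_k\geq\max(kP_k,T_{k-1}+1)$, with $T_0:=0$. Let $v_k$ be given by Proposition~\ref{step} for $h_k$, $\mathcal O=\{O_1,\ldots,O_k\}$, $s=s_k$ and $\kappa=k$. Choose a rational $\epsilon_k>0$ so small that $\|\epsilon_kv_k\|_{\lambda+k}\leq2^{-k-1}\delta$ and
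\begin{equation}\label{slow}
\|\tau_u^{v_k}(O_i)-O_i\|\leq\min(2^{-k},s_k^3)\qquad\text{for }i\leq k,\ |u|\leq\epsilon_kT_k .
\end{equation}
Set $h_{k+1}:=h_k+\epsilon_kv_k$, which is again solvable.

The sequence $h_k$ converges in $\mfa_{\exp}$ to a density $h$ with $\|h-D\|_\lambda<\delta$. Summing (\ref{slow}) and using Lemma~\ref{dyn}(c), we get
\begin{equation}\label{shadow}
\|\tau^h_t(O_i)-\tau_t^{h_k}(O_i)\|\leq2^{1-k}\qquad\text{for }i\leq k,\ |t|\leq T_k .
\end{equation}
Lemma~\ref{twoscale} with $T\to\infty$, together with (\ref{slow}), gives
\begin{equation}\label{averages}
\|\E_{h_{k+1}}O_i-\E_{h_k}\E_{v_k}O_i\|\leq2s_k^3\qquad\text{for }i\leq k .
\end{equation}
We shall twice use an elementary fact about bounded sequences. If $w_k\in(0,1)$, $\sum_kw_k=\infty$ and $x_{k+1}\leq(1-w_k)x_k+w_k(y_k+o(1))$, then $\limsup x_k\leq\limsup y_k$. Fix $O=O_i$.

(a) Proposition~\ref{step}(b) and (\ref{averages}) imply
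\[
a_{h_{k+1}}(O)\leq(1-s_k^2)\,a_{h_k}(O)+s_k^2\,\big(b_{h_k}(O)+Cs_k\big),\qquad k\geq i .
\]
By Lemma~\ref{eq}(b) we have $\limsup b_{h_k}(O)\leq b_h(O)$. Hence $\limsup a_{h_k}(O)\leq b_h(O)$.

Let $\omega\in\mS$ be $\tau^h$-invariant. Averaging (\ref{shadow}) over $t\in[0,P_k]$ gives $\omega(O)\leq a_{h_k}(O)+2^{1-k}$. Thus $\omega(O)\leq b_h(O)$ for all $O=O_i$. By the Hahn-Banach theorem, $\omega$ lies in the closed convex hull of $\mE_h$. This set is compact by Lemma~\ref{eq}(b), so $\omega$ is the barycentre of a probability measure on it.

(b) Put $x_k:=\omega(\E_{h_k}O)$ and $y_k:=b^{s_k}_{h_k}(O,\omega(h_k))$. For large $k$ we have $\omega\in\mC_k$. Then Proposition~\ref{step}(c) and (\ref{averages}) give
\[
x_{k+1}\leq(1-w_k)x_k+w_k(y_k+Cs_k),\qquad w_k:=1-(1-s_k^2)^2\geq s_k^2 .
\]
By Lemma~\ref{eq}(b), $\limsup y_k\leq b^0_h(O,e)$. Hence $\limsup x_k\leq b_h^0(O,e)$.

We must also control the intermediate times. Let $T\in[T_k,T_{k+1}]$. We apply (\ref{shadow}) with $k+1$ in place of $k$, then Lemma~\ref{twoscale}, and then Proposition~\ref{step}(a) to the state $\omega\circ\E_{h_k}$. As $k\to\infty$, uniformly in $T$,
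\begin{align*}
\frac1T\int_0^T\omega(\tau^h_t(O))\,dt&=\frac1T\int_0^T\omega\big(\tau^{h_k}_t\tau^{v_k}_{\epsilon_kt}(O)\big)\,dt+o(1)\\
&=\frac1T\int_0^T\omega\big(\E_{h_k}\tau^{v_k}_{\epsilon_kt}(O)\big)\,dt+o(1)=x_k+o(1).
\end{align*}
So every limit point $\bar\omega$ of the time averages satisfies $\bar\omega(O_i)\leq b^0_h(O_i,e)$ for all $i$. Since $\mE_h(e)$ is compact and convex, $\bar\omega\in\mE_h(e)$.

For the last claim, let $\mu_T$ be the distribution of $\omega\circ\tau^h_t$ for $t$ uniform in $[0,T]$. Let $\mu$ be a weak limit point of $\mu_T$. By Lemma~\ref{dyn}(b), $\mu$ is supported on states of energy $e$. By what we have just shown, its barycentre lies in $\mE_h(e)$.

If $e=e_\pm(h)$, then $\mu(\mE_h(e))=1$ by Lemma~\ref{eq}(a). Otherwise $\int S\,d\mu$ equals the maximal entropy at energy $e$. So $\mu$-almost every state attains this maximum, and again $\mu(\mE_h(e))=1$. As the complement of $\mathcal U$ is closed, its $\mu_T$-measure tends to zero.
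\end{proof}

\section{Conserved quantities and eigenvectors}\label{consequences}

In this section $h$ is a density with properties (a) and (b) of Theorem~\ref{main}. We first determine all extensive conserved quantities. No decay is required of their densities beyond membership in $\mfa$.

\begin{corollary}\label{charges}
Suppose that $e_-(h)<\tr(h)<e_+(h)$. Let $Q=Q^*\in\mfa$ satisfy $\nu(\tau^h_t(Q))=\nu(Q)$ for all $\nu\in\mS$ and all $t$. Then there are $c_1,c_2\in\mathbb R$ with $\nu(Q)=c_1\nu(h)+c_2$ for all $\nu\in\mS$.
\end{corollary}
\begin{proof}
Let $\omega\in\mS$ have energy $e_0:=\tr(h)$. By Lemma~\ref{dense} there are clustering states $\omega_j\to\omega$. Theorem~\ref{main}(b) provides $\nu_j\in\mE_h$ with $\nu_j(h)=\omega_j(h)$ and $\nu_j(Q)=\omega_j(Q)$. By Lemma~\ref{eq}, every limit point of $\nu_j$ lies in $\mE_h(e_0)=\{\tr\}$. Hence $\omega(Q)=\tr(Q)$.

Thus the convex set $\{(\nu(h),\nu(Q))\,|\,\nu\in\mS\}$ meets the vertical line over $e_0$ in a single point. Since $e_0$ is interior to its projection on the first axis, the set lies in a non-vertical line.
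\end{proof}

The hypothesis on $\tr(h)$ is an open condition. It therefore holds if the classical density $D$ satisfies it and $\delta$ is small.

The second corollary concerns arbitrary initial states and \emph{all} eigenvectors of the finite volume Hamiltonians $H_\Lambda:=\sum_{X\subset\Lambda}\Phi(X)$.

\begin{corollary}
The following states are mixtures of equilibrium states of $h$:
\begin{enumerate}
\item[(a)] all limit points of $T^{-1}\int_0^T\omega\circ\tau^h_t\,dt$, for any $\omega\in\mS$;
\item[(b)] all limit points of $|\Lambda|^{-1}\sum_{x\in\Lambda}\omega_\Lambda\circ\theta_x$ along growing cubes $\Lambda$, where $\omega_\Lambda$ is any state which restricts on $\Lambda$ to an eigenstate of $H_\Lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Theorem~\ref{main}(a) it suffices to show that these states are translation invariant and stationary. Only stationarity in (b) needs comment. For local $A$ with $\theta_x(A)$ supported in $\Lambda$ we have $\omega_\Lambda([H_\Lambda,\theta_x(A)])=0$. The norm of $\i[H_\Lambda,\theta_x(A)]-\theta_x(\delta_h(A))$ tends to zero with growing distance of $x$ from the complement of $\Lambda$. So the limit state vanishes on $\delta_h(\mfa_{\rm loc})$, and $\mfa_{\rm loc}$ is a core.
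\end{proof}

In (b) the local temperature may vary on large scales. Apart from this, no sequence of eigenvectors, however exceptional, has non-thermal averages of local observables.

\section{Examples}\label{examples}

Let $q=2$, and take for $D$ the Ising density
\[
D=-J\sum_{j=1}^d\sigma^{(3)}_0\sigma^{(3)}_{e_j}-\mathsf h\,\sigma^{(3)}_0,\qquad(J,\mathsf h)\neq(0,0).
\]
Here $\tr(D)=0$, and suitable periodic configurations have energy of either sign. So Theorem~\ref{main} and Corollary~\ref{charges} apply. Under $\tau^D$ every single $\sigma^{(3)}_x$ is conserved. An arbitrarily small translation invariant perturbation, with tails decaying faster than any exponential, leaves the energy as the only extensive conserved quantity and makes every translation invariant product state thermalize. No restriction on the temperature is needed.

For spin chains the conclusion takes its most familiar form.

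\begin{corollary}
Let $d=1$ and let $h$ be as in Theorem~\ref{main}. Let $\omega\in\mS$ be clustering, with $e_-(h)<\omega(h)<e_+(h)$. Then there is a KMS state $\omega_\beta$ with $\omega_\beta(h)=\omega(h)$ such that
\[
\lim_{T\to\infty}\frac1T\int_0^T\big|\omega(\tau^h_t(A))-\omega_\beta(A)\big|\,dt=0\qquad\text{for all }A\in\mfa .
\]
\end{corollary}
\begin{proof}
Put $e:=\omega(h)$. All elements of $\mE_h(e)$ solve the variational principle at any $\beta\in\mathbb R$ which is a slope of support of the maximal entropy at $e$. In one dimension $\|\Phi(X)\|$ decays faster than any exponential of $|X|$. For such interactions the solution is unique \cite[Theorem IV.6.1]{Si93}, and it is a KMS state \cite[Theorem 6.2.42]{BR}. Now apply Theorem~\ref{main}(b).
\end{proof}

\section{Outlook}\label{outlook}

\subsection{Finite range and typical interactions}

Each step of our construction adds a term of much longer range than the previous ones. Whether a finite range interaction can satisfy Theorem~\ref{main} remains open. So does the question whether its conclusions hold on a residual subset of all densities. Our Hamiltonians are limits of solvable ones, and we have no argument for densities outside this closure.

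\subsection{Rates and recurrences}

The proof gives no useful rate of convergence. Moreover, the exceptional times in Theorem~\ref{main}(b) do occur. By (\ref{shadow}), $\tau^h_t(A)\to A$ for every $A\in\mfa$ along the multiples $t=kP_k$ of the periods, if we choose $P_k\geq1$. It would be interesting to construct a Hamiltonian for which clustering states converge to equilibrium along all times.

\appendix

\section{Proof of Lemma~\ref{count}}\label{counting}

Write $e_\pm:=e_\pm(D)$, and let $S_D(e)$ be the maximal mean entropy at energy $e$. Suppose that the lemma fails along a sequence $m\to\infty$. For each such $m$ choose an offending sector. Let $E$ be its energy and $\mathcal N$ the number of its configurations which extend the prescribed one. Passing to a subsequence, we may assume that $E/n\to e$, and that for one fixed $i$ the rank of $P_i$ in the sector is at least $\max(1,\mathcal N/2p)$.

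\medskip\noindent\emph{Upper bound.} Normalize $P_i$, restricted to the sector, to a density matrix on $B$. Take its tensor product over a tiling of $\Z^d$ by translates of $B$, and average over translations. The resulting state $\nu_m\in\mS$ satisfies
\[
S(\nu_m)=n^{-1}\log\operatorname{rank}P_i,\qquad\nu_m(D)=e+o(1),\qquad\nu_m(O_i)\geq b^\eta_D(O_i,E/n)+\eta-o(1).
\]
Along a further subsequence $\nu_m\to\nu$. Then $\nu(D)=e$ and $\nu(O_i)\geq b_D^0(O_i,e)+\eta$, so $\nu\notin\mE_D(e)$. By Lemma~\ref{eq}(a), this forces $e_-<e<e_+$ and $S(\nu)<S_D(e)$. Upper semicontinuity gives
\begin{equation}\label{upper}
\limsup n^{-1}\log\mathcal N<S_D(e).
\end{equation}

\noindent\emph{Lower bound.} We show that $\liminf n^{-1}\log\mathcal N\geq S_D(e)$, which contradicts (\ref{upper}). The only difficulty is that the energy must equal $E$ exactly.

Consider the energy differences between configurations on $\Z^d$ which differ at finitely many sites. They form a group, since two modifications can be performed far apart. This group is discrete because $D$ is rational, and it is non-zero because $e_-<e_+$. Call its positive generator $\Delta$. On some fixed cube there are thus two configurations which agree within distance $2R$ of its complement, and whose energies differ by $\Delta$.

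Let $c$ bound the energy change caused by altering one site, and fix an integer $J\geq c/\Delta$. As $|F|=o(n)$, for large $m$ we can place $2J$ disjoint copies of this cube in $B\setminus F$. We fill $J$ of them with each of the two configurations, and call this the reservoir. By switching cubes of the reservoir we can change the energy by any multiple of $\Delta$ of modulus at most $c$.

Fix $\vartheta\in(0,1)$ and put $\zeta:=\min(e-e_-,e_+-e)$. Split $B$ into two slabs $B_1,B_2$ with $|B_2|=\vartheta n+o(n)$. Take a state in $\mE_D(e)$ and consider its distribution of configurations on a cube of fixed large side $k$. This distribution has Shannon entropy at least $k^dS_D(e)$. Its mean energy inside the cube is $(e+O(1/k))k^d$. Fill $B_1$, up to $o(n)$ sites, with independent samples. By the law of large numbers and the asymptotic equipartition property, there are at least
\[
\exp\big((1-\vartheta)S_D(e)\,n-o(n)\big)
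\]
configurations on $B_1$ whose energy inside $B_1$ is within $\zeta\vartheta n/2$ of $e|B_1|$.

On $B_2$ there is a configuration of energy at most $e_-|B_2|+o(n)$, because a state of energy $e_-$ has this mean value. Likewise there is one of energy at least $e_+|B_2|-o(n)$. Combine one of the above configurations on $B_1$ with either of these two, and add the collar of the sector. Then overwrite $F$ and the reservoir with their prescribed contents, which changes the energy by $o(n)$. For large $m$ the two resulting energies lie on opposite sides of $E$.

Pass from one configuration to the other by changing one free site of $B_2$ at a time. At some point the energy is within $c$ of $E$. The discrepancy is a multiple of $\Delta$, since the sector contains a configuration with the same collar and energy $E$. We remove it using the reservoir.

In this procedure only $o(n)$ sites of $B_1$ were overwritten. Hence $\log\mathcal N\geq(1-\vartheta)S_D(e)\,n-o(n)$. Letting $\vartheta\to0$ completes the proof. \qed

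\section{Clustering states}

\begin{lemma}\label{cluster}
Let $\alpha$ be a finite product of automorphisms $\tau^g_s$ with local $g$, and let $\kappa\geq1$. As $m\to\infty$, uniformly in $\omega\in\mC_\kappa$:
\begin{enumerate}
\item[(a)] $\omega(\alpha(M))$ decays faster than any power of $m$;
\item[(b)] in the state $\omega\circ\alpha$, the mean of $H_B/n$ tends to $\omega(\alpha(D))$ and its variance tends to zero.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For one of the symbols $0,1$, the projection $p_0$ onto that symbol at the origin satisfies $\omega(\alpha(p_0))\leq1/2$. Put $J:=\lfloor\sqrt m\rfloor$. The frame of order $m$ prescribes this symbol at $J$ sites $z_1,\ldots,z_J$ of mutual distance at least $J$. Hence $M\leq\prod_j\theta_{z_j}(p_0)$.

By Lemma~\ref{dyn}(a), replacing $\alpha(p_0)$ by $\alpha(p_0)^{(\lfloor J/3\rfloor)}$ changes the expectation of the product by $O(J\e^{-J})$. The new factors have supports at distance at least $J/3$. Splitting them off one at a time, we obtain
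\[
\omega(\alpha(M))\leq2^{-J}+O(J\e^{-J})+\kappa J^{2d+2}\e^{-J/(3\kappa)} .
\]

(b) The same approximation shows that the covariance of $\alpha(D)$ and $\theta_x(\alpha(D))$ tends to zero as $|x|\to\infty$, uniformly on $\mC_\kappa$. The operator $H_B$ is a sum of $n+o(n)$ distinct translates of $D$.
\end{proof}

\begin{lemma}\label{dense}
Clustering states are weak$^*$ dense in $\mS$.
\end{lemma}
\begin{proof}
Let $\nu\in\mS$ and $\pi\in(0,1)$. Select each site independently with probability $\pi$. Assign every site to the nearest selected site in the Euclidean metric, breaking ties lexicographically. The resulting Voronoi regions are almost surely finite. Take the tensor product of the restrictions of $\nu$ to these regions, and let $\omega_\pi\in\mS$ be its expectation.

As $\pi\to0$, any fixed finite set lies in a single region with probability tending to one. Hence $\omega_\pi\to\nu$.

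Now let $X,Y$ be finite sets at distance $r$. Outside an event of probability $O((|X|+|Y|)\e^{-cr})$, with $c=c(\pi)>0$, every site of $X\cup Y$ has a selected site within Euclidean distance $r/3$. In that case no region meets both $X$ and $Y$. Moreover, the partitions induced on $X$ and on $Y$ are then determined by the selections in the $r/3$-neighbourhoods of these sets, which are independent. So $\omega_\pi$ is clustering.
\end{proof}

\end{document}
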